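\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\brho}{\bar\rho}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\allowdisplaybreaks

\begin{document}
\title[The inviscid limit of density patches]{On the inviscid limit of the density patch problem for the inhomogeneous Navier--Stokes equations}
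\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Lions's weak solutions issued from a patch of fluid in vacuum converge, as the viscosity vanishes, to the solution of the free boundary Euler equations. This holds in every dimension, as long as the Euler solution is regular, has positive pressure and satisfies the Taylor sign condition. Both sign conditions are automatic for nontrivial irrotational flows. The same estimate gives weak-strong uniqueness for the free boundary Euler equations. It also justifies the water wave equations as the limit of air--water flows in which viscosity, air density and surface tension vanish independently. For constant viscosity $\e$ in $\R^2$ and $\R^3$, we show that the optimal rate is $\e^{3/4}$. In $\R^2$ the Taylor condition alone suffices, and the interface converges uniformly.
\end{abstract}
\maketitle

\section{Introduction}

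Let $\cO$ be $\R^d$ or a flat torus $\T^d$, with $d\ge2$. We study the small viscosity limit of the inhomogeneous incompressible Navier--Stokes equations
\begin{equation}\label{INS}
\left\{\begin{array}{l}
\pa_t\rho+\dive(\rho u)=0,\qquad \dive u=0,\\
\pa_t(\rho u)+\dive(\rho u\otimes u)-\dive(2\mu(\rho)Du)+\na P=\rho f,\\
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $P$, and $Du$ is the symmetric part of $\na u$. The force $f$ is bounded, and has compact support if $\cO=\R^d$.

Global weak solutions were constructed by Kazhikhov \cite{K}, Simon \cite{S} and Lions \cite{PL}. By a \emph{Lions solution} we mean a weak solution in the sense of \cite[Theorem 2.1]{PL}. It satisfies the energy inequality. It exists whenever $\mu$ is continuous and positive, $\rho_0\ge0$ is bounded with compact support, and $\sqrt{\rho_0}u_0\in L^2$. For $d=2$, constant viscosity and no vacuum, uniqueness was proved in \cite{HSWZ2}; see also \cite{Sk}.

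\subsection{The density patch problem at high Reynolds number}

Lions \cite[p.~34]{PL} asked whether a patch $\rho_0=1_{\Omega_0}$ surrounded by vacuum keeps the regularity of its boundary. The case of two positive densities was treated in \cite{LZ,GG}, and vacuum was reached by Danchin and Mucha \cite{DM} and by Prange and Tan \cite{PT}. Hao, Shao, Wei and Zhang \cite{HSWZ} answered the question in $\R^2$ for $u_0\in H^1$: the Lions solution is unique, and the patch stays $C^{1,\alpha}$. Rougher velocities are considered in \cite{SV,V}.

In these works the viscosity is fixed, and the bounds degenerate as it tends to zero. Formally, the patch should then follow the free boundary Euler equations
\begin{equation}\label{FBE}
\left\{\begin{array}{l}
\pa_tv+v\cdot\na v+\na p=f,\quad \dive v=0\quad\text{in }\Omega_t,\\
p=0\quad\text{on }\Gamma_t:=\pa\Omega_t,\qquad \Omega_t\text{ is transported by }v,
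\end{array}\right.
\end{equation}
which describe liquid drops and water waves. This leads to the following question.

\smallskip
{\it Do the Lions solutions with density patch data converge to the solution of \eqref{FBE} as the viscosity tends to zero?}
\smallskip

System \eqref{FBE} is locally well-posed under the Taylor sign condition \cite{Wu,Li,CS,ZZ,IPTT}, and can be ill-posed without it \cite{Eb}. Masmoudi and Rousset \cite{MR} derived it from the one-phase free surface Navier--Stokes equations, by proving uniform conormal estimates for smooth solutions; see also \cite{WX}. In their model the vacuum carries no viscous stress, so it is not \eqref{INS}.

A related problem is to derive \eqref{FBE} from two ideal fluids when the lighter density tends to zero. Here the Kelvin--Helmholtz instability intervenes. The results of \cite{CCS,Pu,La} concern smooth interfaces, and need enough surface tension to stabilize them.

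A Lions solution has no known regularity that is uniform in the viscosity, and for $d\ge3$ it is not known to have a regular interface at all. The usual tool at this level is the relative energy \cite{Da,BDS}. For discontinuous densities, the arguments of \cite{PT,HSWZ,CSV,FH} use viscosity to control the difference of the densities, and so do not survive the limit.

\subsection{Main results}

We first describe the Euler solutions. Put
\[
Q=\{(t,x):0\le t\le T,\ x\in\overline{\Omega_t}\},\qquad \vt(t,x)=\min\{1,\dist(x,\Gamma_t)\},
\]
and let $\Gamma=\bigcup_t\{t\}\times\Gamma_t$. We call a solution of \eqref{FBE} \emph{regular} if the following hold.
\begin{itemize}
\item[(H1)] $Q$ is compact, and $\cO\setminus\overline{\Omega_0}$ is nonempty and connected. There is $\phi\in C^1([0,T]\times\cO)$ with $\Omega_t=\{\phi(t,\cdot)<0\}$ and $\na\phi\ne0$ on $\{\phi=0\}$. The functions $v,p$ are Lipschitz on $Q$. We fix a bounded Lipschitz extension of $v$, still called $v$, and its flow $X_t$ maps $\Omega_0$ onto $\Omega_t$.
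\item[(H2)] Near $\Gamma$, the functions $v,p$ are $C^1$ on the fluid side, and $\na p$ and $f$ are $C^{1/2}$ in $x$, uniformly in $t$. Moreover $|\pa_tp+v\cdot\na p|\le C\vt$ in $\Omega_t$.
\end{itemize}
For smooth solutions the last bound follows from $p|_\Gamma=0$. With $n$ the outer normal, we use two sign conditions on $[0,T]$:
\begin{itemize}
\item[(T)] $-\pa_np\ge c_0>0$ on $\Gamma_t$ (the Taylor condition);
\item[(P)] (T) holds, and $p>0$ in $\Omega_t$.
\end{itemize}

The competing solutions need very little structure.

\begin{defn}\label{def}
Let $\e\ge0$, $0\le\rho_0\le1$, $\rho_0(1+|u_0|^2)\in L^1$ and $\cD_0\ge0$. A pair $(\rho,u)$ with $0\le\rho\le1$ and $\rho(1+|u|^2)\in L^\infty(0,T;L^1)$ is \emph{$\e$-admissible} if the following holds. There are a matrix field $S\in L^2((0,T)\times\cO)$, a function $\cD\in L^\infty(0,T)$, and a weakly measurable family of matrix-valued measures $\cM(t)$ of total variation at most $d\,\cD(t)$, such that
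\begin{gather}
\Big[\int\rho\psi\Big]_0^t=\int_0^t\!\!\int\rho(\pa_t\psi+u\cdot\na\psi),\label{mass}\\
\Big[\int\rho u\cdot\varphi\Big]_0^t=\int_0^t\!\!\int\big(\rho u\cdot(\pa_t\varphi+u\cdot\na\varphi)-S:\na\varphi+\rho f\cdot\varphi\big)+\int_0^t\!\!\int\na\varphi:d\cM,\label{mom}\\
\Big[\frac12\int\rho|u|^2+\cD\Big]_0^t+\frac1{2\e}\int_0^t\!\!\int|S|^2\le\int_0^t\!\!\int\rho f\cdot u\label{en}
\end{gather}
for all $\psi,\varphi\in C_c^\infty([0,T]\times\cO)$ with $\dive\varphi=0$, and a.e.\ $t$. The values at time $0$ are $\rho_0,u_0,\cD_0$. If $\e=0$, we require $S=0$ and omit the term $|S|^2/2\e$.
\end{defn}

This class contains:
\begin{itemize}
\item all Lions solutions with $\rho_0\le1$ and $\mu\le\e$, with $S=2\mu(\rho)Du$, $\cM=0$, $\cD=0$;
\item classical solutions of \eqref{FBE} and of the one-phase free surface Navier--Stokes equations, extended by zero;
\item weak and measure-valued solutions of \eqref{INS} with $\mu=0$ and $\rho\le1$ that obey the energy inequality, $\cM$ being the Reynolds stress;
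\item two-fluid flows with surface tension $\sigma$, classical or in the varifold sense \cite{Ab,FH}. Here $\cD$ is $\sigma$ times the area, and $\cM=-\sigma(I-n\otimes n)\mathcal H^{d-1}$ on the interface.
\end{itemize}

\begin{thm}\label{thm1}
Let $(\Omega_t,v,p)$ be a regular solution of \eqref{FBE} on $[0,T]$ satisfying {\rm(P)}. There is a constant $C$ such that, for every $\e\ge0$ and every $\e$-admissible $(\rho,u)$, the quantity
\[
\cE(t)=\int\rho|u-v|^2\,dx+\int|\rho-1_{\Omega_t}|\,\vt\,dx+\cD(t)
\]
satisfies $\cE(t)\le C(\cE(0)+\e)$ for a.e.\ $t\in(0,T)$.
\end{thm}

The case $\delta=\sigma=0$ of the next statement answers the question above.

\begin{cor}\label{cor1}
In Theorem \ref{thm1}, let $\rho_0=1_{\Omega_0}+\delta1_{\cO\setminus\Omega_0}$ and $\cD_0=\sigma\mathcal H^{d-1}(\Gamma_0)$, where $\e,\delta,\sigma\in[0,1]$ and $\delta=0$ if $\cO=\R^d$. Let $u_0\in L^2$ equal $v(0)$ in $\Omega_0$. Then for a.e.\ $t\in(0,T)$,
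\[
\|\sqrt\rho\,(u-v)(t)\|_{L^2}+\|\rho(t)-1_{\Omega_t}\|_{L^1}\le C(\e+\delta+\sigma)^{1/2},
\]
where $C$ depends only on the Euler solution and on $\|u_0\|_{L^2}$.
\end{cor}

\begin{cor}\label{cor2}
Let $\Omega_0$ be a bounded set of positive measure and $u_0\in L^2(\Omega_0)$. For every $T>0$ there is a $0$-admissible solution with $\rho_0=1_{\Omega_0}$ and $\cD_0=0$. If \eqref{FBE} has a regular solution with these data that satisfies {\rm(P)} on $[0,T]$, then every such $0$-admissible solution has $\rho=1_{\Omega_t}$, $u=v$ in $\Omega_t$, and $\cM=0$.
\end{cor}

\begin{rmk}\leavevmode
\begin{itemize}
\item[(1)] Gravity waves in $\T^{d-1}\times(0,H)$ with free-slip walls are included, overturning ones too, while the surface stays away from the walls. Reflect across $x_d=0$, and take $f=-g\,\mathrm{sgn}(x_d)e_d$ on the doubled torus.
\item[(2)] For smooth irrotational flows, $-\Delta p=|\na v|^2-\dive f$. By the maximum principle and Hopf's lemma, as in \cite{Wu}, (P) then holds for gravity waves and for every connected drop with $f=0$ and nonconstant $v$.
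\item[(3)] No relation between $\e,\delta,\sigma$ is assumed, and any of them may vanish. The results of \cite{MR,CCS,Pu,La} give convergence in stronger norms, but only for smooth solutions.
\item[(4)] The uniqueness theorem of \cite{IPTT} compares two solutions that both have $L^1_t$-Lipschitz velocity and a H\"older continuous normal. In Corollary \ref{cor2} the second solution need not have an interface. To our knowledge, this is the first weak-strong uniqueness theorem for \eqref{FBE}.
\end{itemize}
\end{rmk}

A sign condition is needed. The rotating disc $\Omega_t=B_1$, $v=x^\perp$, $p=(|x|^2-1)/2$ solves \eqref{FBE} in $\R^2$, and the conclusion of Theorem \ref{thm1} fails for it.

\begin{prop}\label{counter}
Let $T>0$. There are viscosities $\e_k\to0$ and smooth patches $D^k\subset B_1$ with $|B_1\setminus D^k|\to0$, and smooth divergence free $u_0^k$ with $\sup_{D^k}|u^k_0-x^\perp|\to0$, whose Lions solutions satisfy, for a.e.\ $t\in(0,T)$,
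\[
\rho^k(t)\rightharpoonup(1+t^2)^{-1}1_{\{|x|^2<1+t^2\}}.
\]
\end{prop}

We now turn to the setting of Lions's question:
\begin{equation}\label{patch}
\cO=\R^d,\quad d\in\{2,3\},\quad f=0,\quad\mu\equiv\e,\quad\rho_0=1_{\Omega_0},\quad u_0=v(0)\text{ in }\Omega_0.
\end{equation}
Let $\cV$ be the space of divergence free $w\in H^1_{loc}$ with $\na w\in L^2$, and with $w\in L^6$ if $d=3$. A Lions solution has $u(t)\in\cV$ for a.e.\ $t$. The \emph{Stokes extension} $V(t)$ is the field of least Dirichlet integral in $\cV$ that equals $v(t)$ in $\Omega_t$.

\begin{thm}\label{thm2}
Assume \eqref{patch}. Let $(\Omega_t,v,p)$ be a regular solution that is $C^\infty$ up to a $C^\infty$ boundary. Assume {\rm(T)} if $d=2$, and {\rm(P)} if $d=3$. For small $\e>0$, every Lions solution satisfies
\begin{equation}\label{rate}
\|\sqrt\rho\,(u-V)\|_{L^\infty_TL^2}+\|\rho-1_{\Omega_t}\|_{L^\infty_TL^1}+\sqrt\e\,\|\na(u-V)\|_{L^2_TL^2}\le C\e^{3/4}.
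\end{equation}
If $\na V$ is not continuous across $\Gamma$, then also
\begin{equation}\label{lower}
\|\sqrt\rho\,(u-V)\|_{L^1_TL^2}\ge c\,\e^{3/4},\qquad c>0.
\end{equation}
This is the case for every nonconstant irrotational $v$.
\end{thm}

For $d=2$, it is proved in \cite{HSWZ} that $u$ has a flow $X^\e_t$ and that $\rho(t)=1_{X_t^\e(\Omega_0)}$.

\begin{thm}\label{thm3}
Under the assumptions of Theorem \ref{thm2} with $d=2$, and for small $\e>0$,
\[
\sup_{0\le t\le T}\ \sup_{x\in\overline{\Omega_0}}|X^\e_t(x)-X_t(x)|\le C\e^{1/4}|\ln\e|^{1/2}.
\]
The same bound holds for the Hausdorff distance from $\pa X^\e_t(\Omega_0)$ to $\Gamma_t$.
\end{thm}

\begin{rmk}
The exponent $3/4$ is the one known for a fixed wall with Navier slip \cite{IS}. We do not prove that the $C^{1,\alpha}$ norm of the interface is bounded uniformly in $\e$. No-slip walls are not covered, nor are times at which the Euler solution has ceased to be regular.
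\end{rmk}

\subsection{Sketch of the proof}

Let $V$ be a divergence free extension of $v$, and put $w=u-V$. The time derivative of $\frac12\int\rho|w|^2$ contains the term $-\int\rho w\cdot(\dot V-f)$, which is linear in $w$. For constant density it vanishes, because $\dot V-f$ is a gradient. For a patch it does not, and it cannot be estimated by the viscosity uniformly in $\e$.

{\bf The main idea} is to continue the Euler pressure into the vacuum as a \emph{negative} function $q$, with $\dot V+\na q-f=O(\vt^{1/2})$. By the mass equation, the linear term is then, up to quadratic errors, the time derivative of
\[
-\int(1_{\Omega_t}-\rho)\,q\,dx.
\]
Since $0\le\rho\le1$, condition (P) gives $(1_{\Omega_t}-\rho)q\approx|1_{\Omega_t}-\rho|\vt$. So this integral can be added to the relative energy, where it measures the displacement of the interface.

Several earlier ideas are related. Brenier \cite{Br} used the pressure to calibrate smooth Euler flows. A confining potential outside the fluid enters the modulated energy of \cite{BCGM}. Fischer and Hensel \cite{FH} use a distance-weighted volume error, which they control by viscosity and surface tension. The distance functional of \cite{IPTT} has a boundary term weighted by the Taylor coefficient.

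For Theorem \ref{thm2}, the Stokes extension reduces the viscous error to an integral over $\Gamma_t$ and a harmless interior term. We estimate it by {\bf a trace inequality that tolerates vacuum} (Lemma \ref{trace}).

For Theorem \ref{thm3}, the rate makes $\na w$ small in $L^2_TL^2$. An argument of Foias--Guillop\'e--Temam type bounds $\na^2u$ in $L^1_TL^2$ by a power of $1/\e$. Logarithmic interpolation then makes $w$ small in $L^1_TL^\infty_{loc}$. This keeps the vacuum away from the interior of the fluid, which is why (T) suffices.

\medskip
\noindent{\bf Notations.}
\begin{itemize}
\item[(1)] $\brho=1_{\Omega_t}$, $w=u-V$, $\dot g=\pa_tg+V\cdot\na g$, and $D_t=\pa_t+v\cdot\na$.
\item[(2)] $B_R$ is the ball of radius $R$ centered at $0$, $x^\perp=(-x_2,x_1)$, and $\adj A$ is the adjugate matrix. We write $L^r_TL^m$ for $L^r(0,T;L^m(\cO))$.
\item[(3)] The constants $c,C>0$ may depend on the Euler solution, on $f$ and on $T$, but not on $\e$ or $(\rho,u)$.
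\end{itemize}

\section{A relative energy inequality for weak solutions}

Let $V$ be a bounded, Lipschitz, divergence free field on $[0,T]\times\cO$. We call it a \emph{test field} if there are compactly supported divergence free fields $V_k$, bounded in $W^{1,\infty}([0,T]\times\cO)$, such that $V_k=V$ for $|x|\le k$ and $\na V_k\to\na V$ in $L^2_TL^2$. This is automatic on the torus, or if $V$ has compact support.

\begin{prop}\label{rel}
Let $(\rho,u)$ be $\e$-admissible, $V$ a test field, and $q$ a bounded Lipschitz function on $[0,T]\times\cO$. Let $\Omega_t$ be the image of a bounded open set under the flow of $V$. Suppose that $R:=\dot V+\na q-f$ vanishes in $\Omega_t$, and that
\begin{equation}\label{cal}
(\brho-\rho)q\ge0,\qquad|\dot q|+|R|^2\le\Lambda|q|\qquad\text{a.e.\ on }\{\rho\ne\brho\}.
\end{equation}
Then $E:=\frac12\int\rho|w|^2+\int(\brho-\rho)q+\cD$ satisfies, for a.e.\ $t$,
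\begin{equation}\label{relin}
E(t)+\int_0^t\!\!\int\Big(\frac{|S|^2}{2\e}-S:\na V\Big)\le E(0)+C\int_0^tE\,ds,
\end{equation}
where $C$ depends only on $\Lambda$ and $V$. In particular,
\begin{equation}\label{basic}
E(t)\le e^{Ct}\Big(E(0)+\frac\e2\|\na V\|_{L^2_TL^2}^2\Big).
\end{equation}
\end{prop}

\begin{proof}
The functions $\rho$, $\rho u$ and $\rho|u|^2$ are integrable. By cutoff and mollification, \eqref{mass} therefore holds for all bounded Lipschitz $\psi$. Apply \eqref{mom} to mollifications of $V_k$, bound the term containing $\cM$ by $C\int_0^t\cD$, and pass to the limit in the other terms. Subtract the result from \eqref{en}, and add \eqref{mass} with $\psi=|V|^2/2$. Since $\pa_tV+u\cdot\na V=\dot V+w\cdot\na V$, we obtain
\begin{multline}\label{r1}
\Big[\frac12\int\rho|w|^2+\cD\Big]_0^t+\int_0^t\!\!\int\Big(\frac{|S|^2}{2\e}-S:\na V\Big)\\
\le\int_0^t\!\!\int\rho w\cdot(\na q-R-w\cdot\na V)+C\int_0^t\cD.
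\end{multline}
Next, \eqref{mass} with $\psi=q$ and the transport of $\Omega_t$ by $V$ give
\[
\Big[\int\rho q\Big]_0^t=\int_0^t\!\!\int\rho(\dot q+w\cdot\na q),\qquad\Big[\int\brho q\Big]_0^t=\int_0^t\!\!\int\brho\,\dot q.
\]
Hence
\[
\int_0^t\!\!\int\rho w\cdot\na q=-\Big[\int(\brho-\rho)q\Big]_0^t+\int_0^t\!\!\int(\brho-\rho)\dot q.
\]
We insert this in \eqref{r1}. By \eqref{cal}, $|(\brho-\rho)\dot q|\le\Lambda(\brho-\rho)q$. The field $R$ is supported outside $\Omega_t$, where $\rho=|\brho-\rho|$. So
\[
2\rho|w||R|\le\rho|w|^2+\Lambda(\brho-\rho)q.
\]
Finally, $\rho|w\cdot(w\cdot\na V)|\le C\rho|w|^2$. This proves \eqref{relin}. Young's inequality and Gr\"onwall's lemma give \eqref{basic}.
\end{proof}

We will also use the following consequence of $|\{\vt<\ell\}|\le C\ell$, valid for $0<\ell\le1$:
\begin{equation}\label{L1}
\|\rho-\brho\|_{L^1}\le C\ell+\ell^{-1}\int|\rho-\brho|\,\vt.
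\end{equation}

\section{The inviscid limit and weak-strong uniqueness}

\subsection{Extension of the Euler solution}

\begin{lem}\label{ext}
Let $(\Omega_t,v,p)$ be regular and satisfy {\rm(T)}. There are a compactly supported test field $V$ and a bounded Lipschitz function $q$ such that $(V,q)=(v,p)$ on $Q$ and, outside $Q$,
\begin{equation}\label{extb}
-C\vt\le q\le-c\vt,\qquad|\dot q|+|\dot V+\na q-f|^2\le C\vt.
\end{equation}
\end{lem}

\begin{proof}
We use a Stein-type reflection that commutes with the divergence, as in \cite{HLZ}, and keep track of material derivatives.

\smallskip
{\bf Step 1. The reflections.} Let $r$ be the regularized distance of Lemma \ref{dist}. Choose a smooth compactly supported field $N(t,x)$ with $N\cdot\na\phi<0$ on $\Gamma$. For $x\notin\overline{\Omega_t}$ close to $\Gamma_t$, and $\lambda$ in a bounded range,
\[
\phi(t,x+\lambda rN)\le Cr-c\lambda r,
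\]
with $c,C$ independent of that range. Fix $\lambda_1>C/c$, and put
\[
\lambda_j=j\lambda_1,\qquad\Phi_j=x+\lambda_jrN,\qquad A_j=\adj\na\Phi_j\qquad(1\le j\le d).
\]
On a small neighborhood $W$ of $Q$, each $\Phi_j(t,\cdot)$ maps the points outside $\overline{\Omega_t}$ into $\Omega_t$. It is the identity on $\overline{\Omega_t}$.

Solve the Vandermonde system $\sum c_j=1$, $\sum c_j\lambda_j^m=0$ for $1\le m\le d-1$. Both $\na\Phi_j$ and $A_j$ are polynomials in $\lambda_j$ of degree at most $d-1$, with constant term $I$. Hence
\begin{equation}\label{moments}
\sum c_j\na\Phi_j=\sum c_jA_j=I.
\end{equation}
On $W$ define
\[
V^\flat=\sum c_jA_j\,v(t,\Phi_j),\qquad q^\flat=\sum c_j\,p(t,\Phi_j).
\]
These equal $v$ and $p$ on $Q$. Outside $Q$, Piola's identity gives
\[
\dive\big(A_j\,v(t,\Phi_j)\big)=\det\na\Phi_j\,(\dive v)(t,\Phi_j)=0.
\]

\smallskip
{\bf Step 2. Estimates in $W\setminus Q$.} Let $x'$ be a point of $\Gamma_t$ nearest to $x$. By Lemma \ref{dist},
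\[
|\Phi_j-x'|+|D_t\Phi_j-v(t,\Phi_j)|\le Cr,\qquad|\na\Phi_j|+|A_j|+r|\na A_j|+|D_tA_j|\le C.
\]
By \eqref{moments}, whenever a derivative falls on $A_j$ we may replace $v(t,\Phi_j)$ by $v(t,\Phi_j)-v(t,x')$, which is $O(r)$. It follows that $|V^\flat-v(t,x')|\le Cr$ and $|\na V^\flat|\le C$. Using \eqref{FBE}, (H2) and \eqref{moments}, we also get
\begin{align*}
D_tV^\flat&=\sum c_jA_j\,(f-\na p)(t,\Phi_j)+O(r)=(f-\na p)(t,x')+O(r^{1/2}),\\
\na q^\flat&=\sum c_j(\na\Phi_j)^T\na p(t,\Phi_j)=\na p(t,x')+O(r^{1/2}),\\
D_tq^\flat&=\sum c_j(D_tp)(t,\Phi_j)+O(r)=O(r).
\end{align*}
Thus $V^\flat$ and $q^\flat$ are continuous across $\Gamma$, with bounded derivatives on both sides. So they are locally Lipschitz in $W$, and $\dive V^\flat=0$ there.

Since $V^\flat-v=O(r)$, we may replace $D_t$ by $\pa_t+V^\flat\cdot\na$ in the formulas above. Integrating the second formula along the segment from $x'$ to $x$ gives
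\[
q^\flat=\pa_np(t,x')\,|x-x'|+O(r^{3/2}).
\]
By (T), after shrinking $W$, the pair $(V^\flat,q^\flat)$ satisfies \eqref{extb} in $W\setminus Q$.

\smallskip
{\bf Step 3. Cutoff.} Let $0\le\zeta\le1$ be smooth, compactly supported in $W$, and equal to $1$ near $Q$. Put $q=\zeta q^\flat-(1-\zeta)$. The function $g=\dive(\zeta V^\flat)=V^\flat\cdot\na\zeta$ is Lipschitz, has mean zero at each time, and is supported away from $Q$.

The set $\cO\setminus\overline{\Omega_t}$ is connected. So we can cover $[0,T]$ by finitely many relatively open intervals $I_i$, and choose smooth bounded domains $U_i$, such that for $t\in I_i$ the domain $U_i$ contains $\operatorname{supp}g(t)$ and stays at a fixed distance from $\Omega_t$. Let $\theta_i(t)$ be a subordinate partition of unity. Let $\mathcal B_i$ be Bogovski\u\i's right inverse of the divergence on $U_i$. On functions of mean zero it maps $L^m$ to $W_0^{1,m}$ and $W_0^{1,m}$ to $W_0^{2,m}$, for $1<m<\infty$ \cite[Chapter III]{Ga}. Taking $m>d$, we see that
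\[
V=\zeta V^\flat-\sum_i\theta_i\mathcal B_ig
\]
is Lipschitz in $(t,x)$, divergence free and compactly supported. Near $Q$ we have $(V,q)=(V^\flat,q^\flat)$. Elsewhere $\vt\ge c$ and $q\le-c$, so \eqref{extb} holds there too.
\end{proof}

\subsection{Proof of the stability theorem and its corollaries}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $(V,q)$ from Lemma \ref{ext}. By (P) and compactness, $c\vt\le q\le C\vt$ in $\Omega_t$. Since $0\le\rho\le1$, we get everywhere
\begin{equation}\label{coer}
(\brho-\rho)q\ge c\,|\brho-\rho|\,\vt.
\end{equation}
Together with (H2) and \eqref{extb}, this gives \eqref{cal}. The difference $V-v$ vanishes in $\Omega_t$ and is $O(\vt)$ outside. Hence $\int\rho|V-v|^2\le C\int|\brho-\rho|\vt$, and $E$ is comparable to $\cE$. The theorem now follows from \eqref{basic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We have $\cE(0)\le C(\delta+\sigma)$. Apply Theorem \ref{thm1}, and then \eqref{L1} with $\ell=\min\{1,(\e+\delta+\sigma)^{1/2}\}$, letting $\ell\to0$ if this number vanishes.
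\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Uniqueness is Theorem \ref{thm1} with $\cE(0)=\e=0$. For existence, take Lions solutions $(\rho^k,u^k)$ with constant viscosities $\e_k\to0$. Their energies are bounded, and $\|S^k\|_{L^2}\le C\sqrt{\e_k}$. Along a subsequence,
\[
\rho^k\rightharpoonup\rho,\qquad\rho^ku^k\rightharpoonup m,\qquad\rho^ku^k\otimes u^k\rightharpoonup\mathcal K
\]
weakly-$*$ in $L^\infty$, in $L^\infty_TL^2$, and in $L^\infty$ in time with values in measures, respectively.

For each vector $\xi$, the function $(\rho,m)\mapsto(m\cdot\xi)^2/\rho$ is convex and lower semicontinuous. Therefore $m=\rho u$ for some $u$, and $\cM:=\mathcal K-\rho u\otimes u$ is nonnegative definite. Put $\cD=\frac12\operatorname{tr}\cM(\cO)$. Multiply \eqref{mass}--\eqref{en} by a nonnegative test function of $t$, integrate, and pass to the limit. This shows that $(\rho,u)$ is $0$-admissible.
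\end{proof}

\subsection{The rotating disc}

\begin{proof}[Proof of Proposition \ref{counter}]
The construction resembles the Euler sprays of \cite{LPS}. By Vitali's covering theorem, there are finitely many discs in $B_1$, with disjoint closures and radii at most $1/k$, whose union $D^k$ has $|B_1\setminus D^k|\le1/k$. Translate the disc of center $x_j$ with velocity $x_j^\perp$, and call the union $D^k_t$. The distances between centers are multiplied by $\sqrt{1+t^2}$, so the gaps between the discs only grow.

For small $\eta>0$, cutting off linear stream functions gives a smooth test field $V$ equal to $x_j^\perp$ in the $2\eta$-neighborhood of the $j$th moving disc. Put $u_0^k=V(0)$ and $q=-\min\{\eta,\dist(x,D^k_t)\}^2$. Then $\dot q=0$. Within distance $\eta$ of $D_t^k$ we have $|R|^2=|\na q|^2=4|q|$. Elsewhere $R$ is bounded and $|q|=\eta^2$.

So Proposition \ref{rel} applies, and $\int\rho|q|\le C_k\e$. Since $\rho\le1$ and mass is conserved, $\rho\to1_{D_t^k}$ in $L^\infty_TL^1$ as $\e\to0$. Choose $\e_k\le1/k$ so that this distance is at most $1/k$. Finally, $1_{D^k_t}$ converges weakly to the image of the measure $1_{B_1}dx$ under $x\mapsto x+tx^\perp$, which is the stated limit.
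\end{proof}

\section{The optimal rate and convergence of the interface}

In this section we assume \eqref{patch}, and the Euler solution is smooth and satisfies (T). The field $V$ is now the Stokes extension; its properties are collected in Lemma \ref{stokes}. Let $q$ be a smooth extension of $p$ that is negative outside $Q$ and equals $-1$ for large $|x|$. By (T), $-q$ is comparable to $\vt$ outside $Q$.

The derivative $\pa_t+V\cdot\na$ is tangent to $\Gamma$. Hence $\dot q=0$ on $\Gamma$, and both traces of $\dot V$ on $\Gamma$ equal $-\na p$. It follows that
\begin{equation}\label{Rsm}
|\dot q|+|\dot V+\na q|\le C\vt\quad\text{everywhere}.
\end{equation}
We fix a ball $B$ containing the $1$-neighborhood of every $\Omega_t$.

\subsection{The upper bound}

\begin{lem}\label{trace}
Let $0\le\rho\le1$, $w\in H^1(\Omega_t)$ and $m=\int_{\Omega_t}(1-\rho)\vt$. For small $\ell>0$,
\[
\int_{\Gamma_t}|w|+\int_{\Omega_t}|w|\le C\ell^{-1/2}\|\sqrt\rho\,w\|_{L^2(\Omega_t)}+C\big(\ell^{1/2}+\ell^{-1}m^{1/2}\big)\|w\|_{H^1(\Omega_t)}.
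\]
\end{lem}

\begin{proof}
Let $L=\{x\in\Omega_t:\ell<\vt<2\ell\}$. Integrating along normal segments gives
\[
\int_{\Gamma_t}|w|\le\frac C\ell\int_L|w|+C\ell^{1/2}\|\na w\|_{L^2(\Omega_t)},\qquad\|w\|_{L^2(L)}\le C\ell^{1/2}\|w\|_{H^1(\Omega_t)}.
\]
Write $|w|=\rho|w|+(1-\rho)|w|$. Since $|L|\le C\ell$ and $\int_L(1-\rho)\le m/\ell$, the Cauchy--Schwarz inequality yields
\[
\int_L|w|\le C\ell^{1/2}\|\sqrt\rho\,w\|_{L^2(\Omega_t)}+Cm^{1/2}\|w\|_{H^1(\Omega_t)}.
\]
This bounds the boundary integral. For the interior integral, use the same splitting and $\int_{\Omega_t}(1-\rho)\le C\ell+m/\ell$.
\end{proof}

\begin{prop}\label{upper}
Suppose that \eqref{coer} holds on $(0,T')$, with $T'\le T$. For small $\e$, the estimate \eqref{rate} holds on $(0,T')$, and
\begin{equation}\label{wH1}
\|w\|_{L^2(0,T';H^1(B))}\le C\e^{1/4}.
\end{equation}
The constants and the threshold for $\e$ do not depend on $T'$.
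\end{prop}

\begin{proof}
By \eqref{coer} and \eqref{Rsm}, Proposition \ref{rel} applies, with $E(0)=0$. From \eqref{basic} and \eqref{L1} we get $\int_B\rho\ge|\Omega_0|/2$ for small $\e$. Poincar\'e's inequality (see \cite[Lemma A.2]{HSWZ}) then gives
\begin{equation}\label{poin}
\|w\|_{H^1(B)}\le C\big(\|\na w\|_{L^2}+E^{1/2}\big).
\end{equation}
Here $S=2\e Du$, and $u(t),V(t)\in\cV$. Therefore
\[
\int\Big(\frac{|S|^2}{2\e}-S:\na V\Big)=\e\int\na u:\na w=\e\|\na w\|_{L^2}^2+\e\int\na V:\na w.
\]
Apply \eqref{green} and Lemma \ref{trace} with $\ell=\sqrt\e$, noting that $m\le CE$. With \eqref{poin}, we find
\begin{align*}
\e\Big|\int\na V:\na w\Big|&\le C\e^{3/4}E^{1/2}+C\big(\e^{5/4}+\e^{1/2}E^{1/2}\big)\big(\|\na w\|_{L^2}+E^{1/2}\big)\\
&\le\frac\e2\|\na w\|_{L^2}^2+CE+C\e^{3/2}.
\end{align*}
Now \eqref{relin} and Gr\"onwall's lemma give
\[
E(t)+\e\int_0^t\|\na w\|_{L^2}^2\,ds\le C\e^{3/2}.
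\]
We conclude by \eqref{L1} with $\ell=\e^{3/4}$, and by \eqref{poin}.
\end{proof}

Under (P), condition \eqref{coer} holds on $(0,T)$. This proves \eqref{rate} for $d=3$.

\subsection{Uniform convergence in two dimensions}

Let $d=2$. The Lions solution depends on $u_0$ only through $\rho_0u_0$, so we take for $u_0$ a fixed divergence free $H^1$ extension of $v(0)$. We use the following facts from \cite[Theorems 1.1 and 1.3, Lemma 3.3 and Section 3.3]{HSWZ}, after rescaling the viscosity to $1$.
\begin{itemize}
\item The Lions solution is unique, $\na u\in L^1_TL^\infty$, and $u\in L^1_TL^\infty_{loc}$. Its flow $X^\e_t$ transports $\rho$.
\item It is a limit, in $L^2_TH^1_{loc}$, of smooth solutions with $0<\rho\le1$ whose initial velocities converge to $u_0$ in $H^1$.
\end{itemize}

\begin{lem}\label{FGT}
For $0<\e\le1$ we have $\|\na^2u\|_{L^1_TL^2}\le C\e^{-2}$.
\end{lem}

\begin{proof}
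By lower semicontinuity it is enough to treat the smooth solutions. Put $y=\|\na u\|_{L^2}^2$ and $a=\pa_tu+u\cdot\na u$. The energy inequality gives $\int_0^Ty\le C/\e$. Since $\rho a=\e\Delta u-\na P$,
\[
\e^2\|\na^2u\|_{L^2}^2+\|\na P\|_{L^2}^2=\|\rho a\|_{L^2}^2\le\|\sqrt\rho\,a\|_{L^2}^2.
\]
As in \cite{LSZ}, multiply the momentum equation by $a$. The trace free matrix $A=\na u$ satisfies $A^2=-(\det A)I$. Hence $A:A^2=0$ and $\dive a=-2\det\na u$, and we obtain
\[
\frac\e2y'+\|\sqrt\rho\,a\|_{L^2}^2=-2\int P\det\na u\le C\|\na P\|_{L^2}\,y.
\]
The last step is the Hardy--BMO estimate of \cite{CLMS}. Thus $\e y'+\|\sqrt\rho\,a\|_{L^2}^2\le Cy^2$. Following \cite{FGT}, we divide by $1+y$ and integrate:
\[
\int_0^T\frac{\|\sqrt\rho\,a\|_{L^2}^2}{1+y}\,dt\le\e\ln(1+y(0))+C\int_0^Ty\,dt\le\frac C\e.
\]
The Cauchy--Schwarz inequality then gives $\e\|\na^2u\|_{L^1_TL^2}\le C/\e$.
\end{proof}

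\begin{proof}[Proof of Theorem \ref{thm3} and of \eqref{rate} for $d=2$]
By (T), there is $r_0\in(0,1)$ such that $p\ge c\vt$ on $Q\cap\{\vt\le r_0\}$. The function
\[
G(t)=\max_{\overline{\Omega_0}}|X^\e_t-X_t|
\]
is continuous, and $G(0)=0$. Let $[0,T']$ be the largest subinterval of $[0,T]$ starting at $0$ on which $G\le r_0$.

Let $t\le T'$ and $\dist(x,\Gamma_t)>r_0$. The straight homotopy from $X_t$ to $X^\e_t$ avoids $x$ on $\Gamma_0$. So these two homeomorphisms have the same degree on $\Omega_0$ at $x$, which means that $\rho(t,x)=\brho(t,x)$. Therefore \eqref{coer} holds on $(0,T')$, and Proposition \ref{upper} applies.

For $0<h\le1/2$ we have the Brezis--Gallouet type bound \cite{BG}
\[
\|w\|_{L^\infty(B)}\le C|\ln h|^{1/2}\|w\|_{H^1(B)}+Ch^{1/2}\|w\|_{W^{1,4}(B)}.
\]
To see it, extend $w$ to $\R^2$ and mollify at scale $h$. Bound the mollification by the Cauchy--Schwarz inequality in Fourier variables, and the remainder by Morrey's inequality. Since $V$ is Lipschitz,
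\[
\|w\|_{W^{1,4}(B)}\le C\big(1+\|w\|_{H^1(B)}+\|\na^2u\|_{L^2}\big).
\]
Take $h=\e^6$. Then \eqref{wH1} and Lemma \ref{FGT} give
\[
\int_0^{T'}\|w\|_{L^\infty(B)}\,dt\le C\e^{1/4}|\ln\e|^{1/2}.
\]
On $[0,T']$ the trajectories of $u$ issued from $\overline{\Omega_0}$ stay in $\overline B$. On $\overline{\Omega_0}$, the map $X_t$ is the flow of $V$. By Gr\"onwall's lemma,
\[
G(t)\le e^{T\|\na V\|_{L^\infty}}\int_0^t\|w\|_{L^\infty(B)}\,ds\le C\e^{1/4}|\ln\e|^{1/2}\qquad(t\le T').
\]
For small $\e$ this is less than $r_0$. Hence $T'=T$, and both claims follow.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of \eqref{lower}]
Let $\varphi$ be smooth, divergence free and compactly supported in $(0,T)\times\R^d$. Subtract \eqref{mass} with $\psi=V\cdot\varphi$ from \eqref{mom}. Since $\int\brho\,\varphi\cdot\dot V=-\int_{\Omega_t}\varphi\cdot\na p=0$, we get
\begin{multline}\label{weakw}
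\e\iint\na V:\na\varphi=\iint\big(\rho w\cdot\dot\varphi-\rho\varphi\cdot(w\cdot\na V)\big)+\iint\rho w\cdot(w\cdot\na\varphi)\\
+\iint(\brho-\rho)\varphi\cdot\dot V-\e\iint\na w:\na\varphi.
\end{multline}
Let $J$ be the tangential field of Lemma \ref{stokes}. By assumption, there is $0\le\theta\in C_c^\infty(0,T)$ with $\kappa:=\int_0^T\theta\int_{\Gamma_t}|J|^2>0$.

Near $\Gamma$, let $s$ be the signed distance to $\Gamma_t$ and $n=\na s$. Extend $b=\theta J$ smoothly so that $b\cdot n=0$. Choose $\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)=0$ and $\zeta'(0)=1$. For small $\ell$ put
\[
\varphi^i=\sum_j\pa_j\big(\ell\,\zeta(s/\ell)(b^in^j-b^jn^i)\big)=\zeta'(s/\ell)\,b^i+O(\ell).
\]
This field is divergence free, is supported in $\{|s|\le\ell\}$, and equals $b$ on $\Gamma$. We have $|\dot s|\le C|s|$, because $\Gamma_t$ moves with $V$. Also $\dot V$ is normal on $\Gamma$. Consequently
\[
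|\varphi|+|\dot\varphi|\le C,\qquad|\na\varphi|\le C/\ell,\qquad|\varphi\cdot\dot V|\le C\ell.
\]
By \eqref{green}, the left side of \eqref{weakw} is $\e(\kappa+O(\ell))$. Estimating the four terms on the right with \eqref{rate}, we obtain
\[
\e(\kappa-C\ell)\le C\ell^{1/2}\|\sqrt\rho\,w\|_{L^1_TL^2}+C\ell^{-1}\e^{3/2}+C\ell\,\e^{3/4}+C\ell^{-1/2}\e^{5/4}.
\]
Take $\ell=K\sqrt\e$. The last three terms add up to $C\e(K^{-1}+K\e^{1/4}+K^{-1/2})$. Choosing first $K$ large and then $\e$ small gives \eqref{lower}.

Finally, suppose that $v$ is irrotational and that $\na V$ is continuous across $\Gamma_t$. Outside $\Omega_t$, the curl of $V$ is harmonic, vanishes on $\Gamma_t$, and tends to zero at infinity. So it vanishes. Then $V$ is harmonic in $\R^d$ with $\na V\in L^2$, and hence is constant.
\end{proof}

\appendix
\section{Technical lemmas}

\begin{lem}\label{dist}
Assume {\rm(H1)}. There is a Lipschitz function $r$ on $[0,T]\times\cO$, vanishing on $Q$, such that outside $Q$ its gradient $\na r$ is locally Lipschitz and
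\[
c\vt\le r\le C\vt,\qquad|D_tr|\le Cr,\qquad|\na r|+r|\na^2r|+|D_t\na r|\le C.
\]
\end{lem}

\begin{proof}
The function $h(t,x)=\dist(X_t^{-1}(x),\Omega_0)$ is Lipschitz and comparable to $\dist(x,\Omega_t)$, and $D_th=0$. For $k\ge0$, let $h_k=j_k*h$, where $j_k$ is a spatial mollifier of radius $\kappa2^{-k}$. Fix $\kappa$ so small that $|h_k-h|\le2^{-k}/4$. Then $|\na h_k|\le C$ and $|\na^2h_k|\le C2^k$. For $|\alpha|\le1$,
\[
D_t\pa^\alpha h_k(x)=\int\pa^\alpha j_k(x-y)\,\big(v(x)-v(y)\big)\cdot\na h(y)\,dy=O\big(2^{k(|\alpha|-1)}\big).
\]
Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[\frac34,\infty)$. Put
\[
r=\sum_{k\ge0}2^{-k}\chi(2^kh_k).
\]
The $k$th term vanishes where $h\le2^{-k}/4$, and equals $2^{-k}$ where $h\ge2^{-k}$. Thus $r$ is comparable to $\min\{h,1\}$. At each point outside $Q$, at most three terms have nonzero derivatives, and for these $2^{-k}$ is comparable to $r$. The stated bounds follow from the chain rule.
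\end{proof}

\begin{lem}\label{stokes}
In the setting of Theorem \ref{thm2}, the Stokes extension $V$ is a test field, and is smooth up to $\Gamma$ on each side. Let $V^e$ be its exterior part and $\pi$ the associated Stokes pressure. The jump of $\na V$ on $\Gamma$ is $J\otimes n$, where $J=\pa_nv-\pa_nV^e$ is tangential. For all $w\in\cV$,
\begin{equation}\label{green}
\int\na V:\na w=-\int_{\Omega_t}\Delta v\cdot w+\int_{\Gamma_t}(J+\pi n)\cdot w.
\end{equation}
\end{lem}

\begin{proof}
Let $Y_t$ be the flow of a smooth compactly supported extension of $v$. The Piola transform $w\mapsto\adj(\na Y_t)\,w\circ Y_t$ is an isomorphism of $\cV$. It turns the definition of $V$ into a minimization problem on the fixed domain $\R^d\setminus\overline{\Omega_0}$, with boundary values of zero flux. The boundary values and the quadratic form are smooth in $t$, and the form is uniformly coercive on the fields of $\cV$ that vanish in $\Omega_0$. By the Lax--Milgram lemma, the minimizer is a smooth function of $t$ with values in $\cV$. Boundary regularity for the Stokes system \cite[Chapter IV]{Ga}, applied to successive time derivatives, gives smoothness up to $\Gamma$.

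Outside a fixed ball, $Y_t$ is the identity. There $V$ and $\pa_tV$ solve the homogeneous Stokes system and have bounded Dirichlet integrals. By the asymptotics of such solutions \cite[Chapter V]{Ga}, there is a $C^1$ vector $V_\infty(t)$, equal to zero if $d=3$, such that for large $|x|$
\[
|\na^j\pa_t^m(V-V_\infty)|\le C|x|^{-1-j}\qquad(m\le1,\ j\le2).
\]
Cut off $V-V_\infty$ on the annulus $k<|x|<2k$, and restore the divergence by Bogovski\u\i's operator on that annulus. This changes the gradient by $O(k^{d/2-2})$ in $L^2$. If $d=2$, replace the constant $V_\infty$ by
\[
\na^\perp\Big(\chi\Big(\frac{\ln|x|}{\ln k}\Big)\,V_\infty\cdot x^\perp\cdot(-1)\cdot(-1)\Big)^{\!\sharp}:=\na^\perp\Big(\chi\Big(\frac{\ln|x|}{\ln k}\Big)\big(V_\infty^2x_1-V_\infty^1x_2\big)\Big),
\]
where $\na^\perp=(-\pa_2,\pa_1)$, and $\chi$ is now smooth with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. This field equals $V_\infty$ in $B_k$, and its gradient is $O((\ln k)^{-1/2})$ in $L^2$. We obtain in this way the fields $V_k$ required of a test field.

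Since $V$ is continuous across $\Gamma$, the jump of $\na V$ is $J\otimes n$, and $\dive V=0$ gives $J\cdot n=0$. For smooth compactly supported $w$, formula \eqref{green} follows by integrating by parts on each side. Such fields are dense in $\cV$ for the norm $\|\na w\|_{L^2}+\|w\|_{L^2(B_1)}$. This is classical \cite[Chapter III]{Ga}, up to constants when $d=2$, and constants were approximated above.
\end{proof}

\end{document}
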